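\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathrsfs,mathtools,hyperref}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rmk}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Ap}{\mathcal{A}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\Ls}{\mathscr{L}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\Hf}{\boldsymbol{f}}
\newcommand{\Hg}{\boldsymbol{g}}
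\newcommand{\Hh}{\boldsymbol{h}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Diff}{Diff}
\begin{document}

\title{Derivatives of triple product $p$-adic $L$-functions and $p$-adic heights of Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be the newform of an elliptic curve with good ordinary reduction at $p$. Let $g,h$ be weight one theta series of an imaginary quadratic field, such that $L(f\times g\times h,s)$ has local signs $+1$ and is the product of two $L$-functions of sign $-1$. We compute the derivative of the $f$-unbalanced triple product $p$-adic $L$-function along every first order deformation of $(g,h)$. It is a $p$-adic height of two Heegner points attached to \emph{distinct} ring class characters, taken with respect to id\`ele class characters determined by the deformation. The conductors of $g$ and $h$ are arbitrary.

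When $p$ is inert, we deduce in analytic rank two the leading term formula, up to an algebraic factor, of the $p$-adic Birch and Swinnerton-Dyer conjecture of Bertolini, Seveso and Venerucci for such triples.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}
\subsection{Triple products of first order families}
Throughout, $p\geq5$ is a prime and $E/\Q$ is an elliptic curve with good ordinary reduction at $p$. Its newform is $f$, and $\alpha$ is the unit root of $X^2-a_p(f)X+p$. Let $K$ be an imaginary quadratic field of discriminant $-d_K$ prime to $p$, and let $\sigma$ denote complex conjugation.

Take two finite order characters $\eta_1,\eta_2$ of $G_K$, of arbitrary conductors, with theta series $g$ and $h$. Put $\varphi=\eta_1\eta_2$ and $\psi=\eta_1\eta_2^\sigma$. Let $F$ be a number field containing $\alpha$ and the values of $\eta_1,\eta_2$. We realize $\rho_i=\Ind_K^\Q\eta_i$ on an $F$-vector space $V_i$ and $\rho=\rho_1\otimes\rho_2$ on $V=V_1\otimes V_2$. Then
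\[
L(E,\rho,s)=L(E/K,\varphi,s)\cdot L(E/K,\psi,s).
\]
We work under the following hypotheses:
\begin{itemize}
\item[(A)] $\eta_i\neq\eta_i^\sigma$ for $i=1,2$, and $\eta_1\eta_2$ is trivial on the id\`eles of $\Q$;
\item[(B)] the local root numbers of $L(E,\rho,s)$ are $+1$ at all finite primes;
\item[(C)] $L(E/K,\varphi,s)$ has sign $-1$.
\end{itemize}
By (A), $g$ and $h$ are cuspidal and $\varphi,\psi$ are ring class characters. Hypothesis (B) is the usual one in the unbalanced setting. With (C), it implies that $L(E/K,\psi,s)$ also has sign $-1$. Let $H$ be the field cut out by $\rho_1\oplus\rho_2$. The Heegner points attached to $\varphi$ and $\psi$ on a suitable Shimura curve give two elements
\[
\bP,\ \bQ\ \in\ E(\rho):=(E(H)\otimes V)^{G_\Q}.
\]

Marannino \cite{Mar2023} lets $g$ and $h$ vary in families of theta series. In the case of generic sign $+1$, he factors the $f$-unbalanced triple product $p$-adic $L$-function into two anticyclotomic ones. Under (C), the $p$-adic $L$-function vanishes identically along such families. However, $H^1(\Q,\ad\rho_i)$ has dimension three, and theta series account for only two dimensions. When $p$ is inert, the remaining direction is the one that Hida families involve, and no factorization is available there. This paper computes the derivative in that direction.

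Let $\eps^2=0$. Let $\pi_g$, $\pi_h$ and $\pi_f$ be the representations of $\GL_2(\A_f^p)$ generated by the $p$-depletions of $g$ and $h$ and by the ordinary stabilization of $f$. In section \ref{secfam} we show that, for all $c_i\in H^1(\Q,\ad\rho_i)$, any vectors $\breve g\in\pi_g$ and $\breve h\in\pi_h$ lift to $p$-adic eigenforms $\tilde g,\tilde h$ over $\bar\Q_p[\eps]$ with Galois representations $(1+\eps c_i)\rho_i$. Let $e_f$ denote ordinary projection followed by projection to the generalized eigenspace of $f$. The square-root triple product $p$-adic $L$-functions of \cite{DR2014,Hsi2021,Loe2023,Mar2023}, restricted to a tangent vector at $(f,g,h)$, are by construction linear functionals of $e_f(\tilde g\tilde h)$.

\subsection{A $p$-adic Gross--Zagier formula}
The pair $c=(c_1,c_2)$ restricts to a homomorphism $G_H\to\End(V)\otimes\bar\Q_p$. Its matrix entries are $p$-adic id\`ele class characters of $H$. The associated Mazur--Tate heights combine into a pairing $\langle\,,\rangle_c$ on $E(\rho)$ (definition \ref{defheight}).

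\begin{teo}[cf.\ theorem \ref{main}]\label{introA}
Assume (A), (B) and (C). There is a non-zero $\GL_2(\A_f^p)$-equivariant map $\tau:\pi_g\otimes\pi_h\to\pi_f$, defined over $F$, such that
\[
e_f(\tilde g\cdot\tilde h)=\eps\cdot\langle\bP,\bQ\rangle_c\cdot\tau(\breve g\otimes\breve h)
\]
for every direction $c$, all $\breve g\in\pi_g$ and $\breve h\in\pi_h$, and all lifts $\tilde g,\tilde h$ in the direction $c$.
\end{teo}

The prime $p$ may be split or inert, and it may divide the conductors of the $\eta_i$. In particular the theta series of infinite slope of \cite{Mar2023} are allowed.

\begin{rmk}
We compare theorem \ref{introA} and its proof with earlier work.
\begin{itemize}
\item[(i)] The formulas of Perrin-Riou \cite{PR1987} and Disegni \cite{Dis2017,Dis2023} pair the Heegner points of $\varphi$ and $\varphi^{-1}$ under the cyclotomic height. Here $\psi\neq\varphi^{\pm1}$, so our points are orthogonal for both the cyclotomic and the N\'eron--Tate height. Every such pair $(\varphi,\psi)$ satisfying the sign conditions occurs, and the theorem computes its height for \emph{every} $p$-adic id\`ele class character of $H$ (remark \ref{allheights}).
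\item[(ii)] The idea that a $p$-adic deformation of a weight one form can replace the derivative of an incoherent Eisenstein series is due to Darmon, Lauder, Pozzi, Rotger and Vonk \cite{DLR2017,DPV2024}. Daas \cite{Daa2025} applied it to CM values of $p$-adic $\Theta$-functions. A lecture of Darmon on work with Lauder and Rotger \cite{Dar2026} proposes to relate Stark--Heegner points to generating series of Gross--Zagier type through deformations of theta series. For an archimedean counterpart, see \cite{Ehl2017}.
\item[(iii)] The comparison of two kernels goes back to \cite{GZ1986}, and the use of the ordinary projector to discard the heights at $p$ goes back to \cite{PR1987}. From \cite{YZZ2013} we take the use of multiplicity one and of test functions with regular support. We express the comparison with Jacquet's orbital integrals \cite{Jac1986}.
\item[(iv)] Two points are specific to our setting. First, the places of $H$ above a given prime carry different weights, so a root of unity must be tracked through the reduction of CM points (proposition \ref{good}). Second, the norm arguments of \cite{PR1987,Dis2023} are made for the cyclotomic character. We show instead that the local heights at $p$ are asymptotically periodic, for any character (proposition \ref{atp}).
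\end{itemize}
\end{rmk}

\subsection{The $p$-adic Birch and Swinnerton-Dyer conjecture}
Assume now that $p$ is inert and that $\eta_1,\eta_2$ are unramified at $p$. Let $\Hf,\Hg,\Hh$ be Hida families through ordinary stabilizations of $f,g,h$. The families $\Hg$ and $\Hh$ do not have CM by $K$. Let $\Ls$ be the square-root $\Hf$-unbalanced $p$-adic $L$-function for non-degenerate test vectors over $F$ (section \ref{secapp}). Let $I$ be the ideal of functions vanishing at the point of weights $(2,1,1)$.

Bertolini, Seveso and Venerucci \cite{BSV2025} construct a skew-symmetric \emph{Garrett--Nekov\'a\v r height} on $E(\rho)$ with values in $I/I^2$. They conjecture that $\Ls^2$ vanishes to order at least $\dim E(\rho)$, and that its leading term is a non-zero algebraic multiple of the discriminant $\mathrm{Reg}_p(E,\rho)$ of this pairing.

\begin{teo}[cf.\ corollary \ref{bsd}]\label{introB}
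In this setting, assume that $E$ does not have CM by a subfield of $H$. If $\ord_{s=1}L(E,\rho,s)=2$, then $\dim E(\rho)=2$, $\Ls^2\in I^2$ and
\[
\Ls^2=\mathrm{Reg}_p(E,\rho)\qquad\text{in }(I^2/I^3)/F^{\times2}.
\]
If $\ord_{s=1}L(E,\rho,s)>2$, then $\Ls^2\in I^4$.
\end{teo}

\begin{rmk}
The derivative formulas at $(2,1,1)$ in \cite{BSV2022a,BSV2022b,Mar2023} concern exceptional zeros at a prime of multiplicative reduction. Here the reduction is good, and the zero is caused by two global points. As in \cite{PR1987}, we do not prove that the $p$-adic height is non-zero. We also determine the algebraic constant only as an element of $F^\times$.
\end{rmk}

\subsection*{Notation and conventions}
We identify $\bar\Q_p$ with $\C$, compatibly with fixed embeddings of $\bar\Q$. The finite ad\`eles are $\A_f$. A subscript $f$ on a $\Q$-algebra means $\otimes\A_f$, and a superscript omits the indicated places. Reciprocity maps send uniformizers to arithmetic Frobenius elements. We write $N$ for the norm of $K/\Q$, and $\ad$ for the full four-dimensional adjoint. The standard additive character is $\mathbf e$. Haar measures give rational volumes to compact open sets.

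\section{First order families of theta series}\label{secfam}
In this section we construct the lifts $\tilde g$ and $\tilde h$. Statements about $g$ apply equally to $h$.

\subsection{$p$-adic modular forms}
Let $\VV$ be the union over all tame levels of Katz's spaces of cuspidal $p$-adic modular functions, with scalars extended to $\bar\Q_p$. We use the following standard facts (cf.\ \cite{Hid2004}).
\begin{itemize}
\item[(a)] A form $\xi\in\VV$ is determined by its Fourier coefficients $a(y,\xi)$, for $y\in\A_f^\times/\Z_p^\times$. Its $q$-expansions on the connected components are $\sum_{n\in\Q_{>0}}a(ny,\xi)q^n$, for $y\in\hat\Z^\times$. Hence
\begin{equation}\label{product}
a(y,\xi\xi')=\sum_{x\in\Q\cap(0,1)}a(xy,\xi)\,a((1-x)y,\xi').
\end{equation}
The coefficients vanish unless $y_p\in\Z_p$, and in that range $U_p$ replaces $y_p$ by $py_p$.
\item[(b)] The group $\GL_2(\A_f^p)$ acts smoothly on $\VV$, respecting products and commuting with $U_p$. We normalize the action so that $\begin{psmallmatrix}u&n\\0&1\end{psmallmatrix}$ changes $a(y,\xi)$ into $\mathbf e(ny)a(uy,\xi)$. In particular, the group algebra can multiply $a(y,\xi)$ by $\one_C(y_\ell)$, for any compact open $C\subset\Q_\ell$ with $\ell\neq p$.
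\item[(c)] At each tame level, the classical cusp forms of all weights and all levels $\Gamma_1(p^r)$ span a dense subspace. The completed Hecke algebra carries a pseudo-character of $G_\Q$, with trace $\mathrm t$ and determinant $\mathrm d$, such that $\mathrm t(\Frob_\ell)=T_\ell$. The operators $\ell\,\mathrm d(\Frob_\ell)$ are the diamond operators, and they respect products.
\item[(d)] For every $\xi$ we have $U_p^n(1-e^{\ord})\xi\to0$. Ordinary forms of weight two are classical.
\end{itemize}

Let $\pi_g\subset\VV$ consist of the forms in the automorphic representation of $g$ whose Kirillov function at $p$ is $\one_{\Z_p^\times}$. Define $\pi_f$ in the same way, using $\alpha^{\ord_p}\one_{\Z_p}$. Fourier coefficients identify $\pi_g$ with the restricted tensor product of the Kirillov models $\pi_{g,\ell}$ for $\ell\neq p$. In our normalization the new vector satisfies $W_{g,\ell}(\ell^n)=a_{\ell^n}(g)$.

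\begin{lemma}\label{classical}
If $\xi\in\VV$ satisfies $U_p\xi=0$ and $T_\ell\xi=a_\ell(g)\xi$ for almost all $\ell$, then $\xi\in\pi_g$.
\end{lemma}
\begin{proof}
By Chebotarev's theorem, $\mathrm t$ and $\mathrm d$ act on $\xi$ through $\rho_1$. So, for a large finite set $S\not\ni p$, the function $a(y,\xi)$ is the product of $\one_{\Z_p^\times}(y_p)$, of the new vectors outside $S\cup\{p\}$, and of a smooth function $W(y_S)$.

Fix $\ell\in S$ and an element $w$ of the Weil group at $\ell$, with image $u\in\Q_\ell^\times$. For a classical eigenform $\xi'$, local-global compatibility \cite{Car1986b} and the asymptotics of Kirillov functions give
\begin{equation}\label{recurrence}
a(u^2y,\xi')-a(uy,\mathrm t(w)\xi')+a(y,\mathrm d(w)\xi')=0
\end{equation}
when $|y_\ell|$ is small. The bound depends only on $u$ and the tame level. Indeed, the left side is a vector of bounded level on which the shift operator $U_\ell$ is nilpotent, and such vectors span a space of bounded dimension in any irreducible representation. By density, \eqref{recurrence} holds for $\xi$.

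The germs of $W$ at $y_\ell=0$ thus generate a finite-dimensional representation of $\Q_\ell^\times$, on which each $u$ is annihilated by the characteristic polynomial of $\rho_1(w)$. If this representation is non-zero, it contains a character $\mu_1$ such that $\mu_1(u)$ is always an eigenvalue of $\rho_1(w)$. Then $\rho_1$ is locally a sum $\mu_1\oplus\mu_2$. The germs lie in the span of $\mu_1,\mu_2$, or of $\mu_1,\mu_1\ord_\ell$ if $\mu_1=\mu_2$. These are precisely the germs of $\pi_{g,\ell}$. Since $\pi_{g,\ell}$ contains all compactly supported functions, $W\in\bigotimes_{\ell\in S}\pi_{g,\ell}$.
\end{proof}

\subsection{Lifts}
\begin{defi}
Let $c_1\in H^1(\Q,\ad\rho_1\otimes\bar\Q_p)$ and $\tilde\rho_1=(1+\eps c_1)\rho_1$. A \emph{lift} of $\breve g\in\pi_g$ in the direction $c_1$ is an element $\tilde g\in\VV[\eps]$ such that $\tilde g\equiv\breve g\bmod\eps$, $U_p\tilde g=0$, and $T_\ell\tilde g=\tr\tilde\rho_1(\Frob_\ell)\,\tilde g$ for almost all $\ell$.
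\end{defi}

\begin{prop}\label{lifts}
Every $\breve g\in\pi_g$ has a lift in every direction, unique modulo $\eps\pi_g$. If $\breve g$ is spherical outside $S$, the lift can be chosen spherical outside $S$. Its Fourier coefficients are then the product of a function of $y_S$, of $\one_{\Z_p^\times}(y_p)$, and of the spherical functions $W_{g,\ell}+\eps W'_{g,\ell}$, for $\ell\notin S\cup\{p\}$, defined by
\[
\sum_{n\geq0}(W_{g,\ell}+\eps W'_{g,\ell})(\ell^n)X^n=\det(1-X\tilde\rho_1(\Frob_\ell))^{-1}.
\]
\end{prop}
\begin{proof}
Uniqueness is lemma \ref{classical}. The last two assertions follow by averaging and from the Hecke relations. As $\pi_g$ is irreducible, it remains to lift one non-zero vector.

Let $\mathbb T$ be the completed Hecke algebra of level $\Gamma_1(M)$, where $M$ is the tame level of $g$. Its components through $g$ have Krull dimension at least $4$, by the Gouv\^ea--Mazur argument \cite[corollary 2.28]{Eme2011}. So the tangent space of $\mathbb T[1/p]$ at $g$ has dimension at least $3$. It injects into $H^1(\Q,\ad\rho_1)$, which has dimension $3$ by \cite[section 3]{BD2016}. Therefore every direction comes from a continuous homomorphism $\lambda:\mathbb T\to\bar\Q_p[\eps]$.

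Any continuous linear functional $\lambda$ on $\mathbb T$ is a uniform limit of linear combinations of classical eigensystems. Hence $\sum_{(n,Mp)=1}\lambda(T_n)q^n$ is a limit of forms of tame level $M^3$. This series is the required lift.
\end{proof}

By (A), the diamond operators act on $\tilde g\tilde h$, modulo $\eps$, through the character of weight two and trivial nebentypus. By (d), the two components of $e^{\ord}(\tilde g\tilde h)$ then lie in a finite-dimensional Hecke module. This defines $e_f(\tilde g\tilde h)$. If $e_f(\breve g\breve h)=0$, then $e_f(\tilde g\tilde h)$ has weight exactly two, so it lies in $\eps\pi_f$.

\section{Heegner points and height pairings}
\subsection{The Shimura curve}
By (B), (C) and the theorem of Tunnell and Saito \cite{Tun1983,Sai1993}, there is an indefinite quaternion algebra $B/\Q$ containing $K$ with the following properties.
\begin{itemize}
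\item The form $f$ transfers to a representation $\pi=\bigotimes\pi_v$ of $B_f^\times$.
\item Each $\pi_v$ has non-zero functionals $\lambda_{\varphi,v}$ and $\lambda_{\psi,v}$, unique up to scalars, which transform under $K_v^\times$ by $\varphi^{-1}$ and $\psi^{-1}$.
\item If $v$ is non-split in $K$, no such functionals exist for the other quaternion algebra over $\Q_v$.
\end{itemize}
The algebra $B$ is split at $p$. Write $B=K\oplus Kj$, where $jt=\bar tj$ and $j^2=b\in\Q_{>0}$ is a $p$-adic unit.

Let $X_\UU$ be the compactified Shimura curve of level $\UU\subset B_f^\times$. For $\beta\in B_f^\times$ put $z(\beta)=[z_0,\beta]$, where $z_0$ is the fixed point of $K^\times$ in the upper half-plane. We normalize the canonical models and the embedding of $K$ so that
\begin{equation}\label{reciprocity}
\rec(t)\,z(\beta)=z(t\beta)\quad(t\in K_f^\times),\qquad\sigma z(\beta)=z(j\beta).
\end{equation}
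The second formula holds because $\sigma[z,\beta]=[\bar z,\beta]$ and $j\bar z_0=z_0$.

As in \cite[chapter 3]{YZZ2013}, we realize $\pi$ as $\varinjlim\Hom(\mathrm{Jac}(X_\UU),E)\otimes\Q$. Its elements are evaluated on all divisors by means of the Hodge class. Composition with transposes gives an invariant pairing on $\pi$. Let $\TT=K^\times/\Q^\times$, viewed as a torus, and let $[\TT]=\TT(\Q)\backslash\TT(\A_f)$. Normalize $\lambda_\varphi=\bigotimes\lambda_{\varphi,v}$ and $\lambda_\psi=\bigotimes\lambda_{\psi,v}$ to be $F$-rational. By multiplicity one there are points $P,Q\in E(H)\otimes F$ such that, for all $\nu\in\pi$,
\begin{equation}\label{heegner}
\int_{[\TT]}\varphi(t)\,\nu(z(t))\,dt=\lambda_\varphi(\nu)P,\qquad
\int_{[\TT]}\psi(t)\,\nu(z(t))\,dt=\lambda_\psi(\nu)Q.
\end{equation}
The group $G_K$ acts on $P$ by $\varphi^{-1}$ and on $Q$ by $\psi^{-1}$. Let $v_i\in V_i$ be an $\eta_i$-eigenvector and $v_i'=\sigma v_i$. We set
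\[
\bP=P\otimes v_1\otimes v_2+\sigma P\otimes v_1'\otimes v_2',\qquad
\bQ=Q\otimes v_1\otimes v_2'+\sigma Q\otimes v_1'\otimes v_2.
\]

\subsection{Heights}\label{secheights}
Let $\chi:G_H\to\bar\Q_p$ be a continuous homomorphism, viewed as an id\`ele class character. It is unramified outside $p$. Mazur and Tate \cite{MT1983} attach to it a canonical symmetric pairing $\langle\,,\rangle_\chi$ on $E(H)$, which is linear in $\chi$ and Galois equivariant.

This pairing is a sum of local symbols $(A,Z)_{\chi,w}$ on divisors of degree zero. We normalize them by $(\mathrm{div}\,R,Z)_{\chi,w}=\chi_w(R(Z))$. For $w\nmid p$, the symbol is $\chi(\Frob_w)$ times N\'eron's intersection symbol. For $w\mid p$, it is given by the $p$-adic sigma function \cite{MT1991}. We need only the following consequence, which holds over any finite extension of $H_w$.
\begin{itemize}
\item[(MT)] Fix $A$ and a residue disc of $E$ containing a rational point. After replacing $A$ by a multiple, there is a meromorphic function $\vartheta$ on the disc, with finitely many zeros and poles, such that $(A,Z)_{\chi,w}=\chi_w(\vartheta(Z))$ for all rational $Z$ of degree zero supported in the disc.
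\end{itemize}

Let $D,D'$ be disjoint divisors on $X_\UU$ over $H$, of degree zero on every geometric component, and suppose that the class of $D$ is $f$-isotypic. Let $(\nu_i)$ and $(\nu_i^\vee)$ be dual bases of $\pi^\UU$. Up to a multiple, $D=\sum(\nu_i^\vee)^*A_i+\mathrm{div}\,R$, where $A_i$ represents $\nu_i(D)$. Put
\begin{equation}\label{symbol}
(D,D')_{\chi,w}=\sum_i(A_i,\nu^\vee_{i*}D')_{\chi,w}+\chi_w(R(D')).
\end{equation}
The sum over all $w$ is $\sum_i\langle\nu_i(D),\nu_i^\vee(D')\rangle_\chi$. For $w\nmid p$, functoriality shows that \eqref{symbol} is $\chi(\Frob_w)$ times N\'eron's symbol on $X_\UU$.

By (A), the bilinear form $(a_1\otimes a_2,b_1\otimes b_2)=(a_1\wedge b_1)(a_2\wedge b_2)$ on $V$ is $G_\Q$-invariant, where we set $v_i\wedge v_i'=1$. We identify $c$ with the homomorphism $c_1\otimes1+1\otimes c_2$ on $G_H$.

\begin{defi}\label{defheight}
The height pairing on $E(\rho)$ in the direction $c$ is
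\[
\Big\langle\sum_iP_i\otimes a_i,\ \sum_kQ_k\otimes b_k\Big\rangle_c=\frac1{[H:\Q]}\sum_{i,k}\langle P_i,Q_k\rangle_{(c(\cdot)a_i,\,b_k)}.
\]
\end{defi}

For $s\in G_H$, let $\chi_i(s)$ be the coefficient of $v_i'$ in $c_i(s)v_i$. Then
\[
(c(v_1\otimes v_2),v_1\otimes v_2')=-\chi_1,\qquad(c(v_1\otimes v_2),v_1'\otimes v_2)=-\chi_2.
\]
The other two terms of $\langle\bP,\bQ\rangle_c$ are the conjugates of these under $\sigma$. Hence
\begin{equation}\label{explicit}
\langle\bP,\bQ\rangle_c=-\frac{\langle P,Q\rangle_{\chi_1}+\langle P,\sigma Q\rangle_{\chi_2}}{[H:K]}.
\end{equation}
In particular, $\langle\bP,\bQ\rangle_c=0$ for deformations induced from $K$.

\begin{rmk}\label{allheights}
Let $\varphi$ and $\psi\neq\varphi^{\pm1}$ be any ring class characters. By Hilbert 90 we can write $\varphi\psi=\eta_1/\eta_1^\sigma$. With $\eta_2=\varphi/\eta_1$, hypothesis (A) holds and $\psi=\eta_1\eta_2^\sigma$. The height $\langle P,Q\rangle_\chi$ depends only on the component of $\chi$ on which conjugation by $G_K$ acts through $(\varphi\psi)^{-1}$. By Shapiro's lemma, every such component is of the form $\chi_1$.
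\end{rmk}

\section{Choice of local test vectors}
In this section we match orbital integrals on $B_v^\times$ with products of Kirillov functions.

Let $S\not\ni p$ be a finite set of primes containing all primes other than $p$ at which $E$, $K$, $\eta_1$ or $\eta_2$ ramifies, or at which $b$ is not a unit. For $v\notin S$, the order $\OO_{B,v}=\OO_{K,v}\oplus\OO_{K,v}j$ is maximal. We give volume one to the image of $\OO_{K,v}^\times$ in $\TT_v$. We enlarge $S$ so that $\lambda_{\varphi,v}$ and $\lambda_{\psi,v}$ are non-zero on the spherical vector for all $v\notin S\cup\{p\}$.

\subsection{Orbital integrals}
Call $\gamma=\gamma_1+\gamma_2j\in B_v^\times$ \emph{regular} if $N\gamma_1\cdot N\gamma_2\neq0$. For regular $\gamma$ put
\[
x(\gamma)=\frac{-bN\gamma_2}{\nrd\gamma}=1-\frac{N\gamma_1}{\nrd\gamma},\qquad
\Omega_v(\gamma)=\eta_1(\bar\gamma_2)\,\eta_2(\bar\gamma_1).
\]
A direct computation gives
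\begin{equation}\label{equiv}
\Omega_v(t_1^{-1}\gamma t_2)=\varphi(t_1)\psi(t_2)\Omega_v(\gamma).
\end{equation}
The group $\TT_v\times\TT_v$ acts freely on the regular elements of $B_v^\times/\Q_v^\times$. By Hilbert 90, the function $x$ identifies the set of orbits with
\[
\XX_v=\{x\in\Q_v\smallsetminus\{0,1\}:\ x/(x-1)\in bN(K_v^\times)\}.
\]
For $\Phi\in C_c^\infty(B_v^\times/\Q_v^\times)$ and $x=x(\gamma)$, define
\[
\Orb_v(x,\Phi)=\iint_{\TT_v^2}(\Omega_v\Phi)(t_1^{-1}\gamma t_2)\,dt_1dt_2,\qquad
J_v(\Phi)=\lambda_{\varphi,v}\big(\pi_v(\Phi)\lambda_{\psi,v}\big).
\]
Here $\pi_v(\Phi)\lambda_{\psi,v}$ is viewed in $\pi_v$ by self-duality. We set $\Orb_v(x,\Phi)=0$ for $x\notin\XX_v$.

\begin{lemma}\label{unram}
Let $v\notin S\cup\{p\}$ and $m\geq1$. Let $\Phi_{v,m}$ be the characteristic function of $\Q_v^\times\{\gamma\in\OO_{B,v}:\ord_v\nrd\gamma=\ord_vm\}$. Then
\[
\Orb_v(x,\Phi_{v,m})=W_{g,v}(xm)\,W_{h,v}((1-x)m).
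\]
\end{lemma}
\begin{proof}
Both sides vanish for $x\notin\XX_v$. Otherwise, scale the elements of the orbit so that $\ord_v\nrd\gamma=\ord_vm$. The integral becomes the sum of $\eta_1(\bar{\mathfrak a}_2)\eta_2(\bar{\mathfrak a}_1)$ over the pairs of integral ideals $\mathfrak a_i=\gamma_i\OO_{K,v}$ with $N\mathfrak a_2=xm\Z_v$ and $N\mathfrak a_1=(1-x)m\Z_v$. This sum is the right-hand side.
\end{proof}

\subsection{The prime $p$}
Identify $B_p$ with $\End_{\Q_p}(K_p)$ so that $j$ acts by $a\mapsto\delta\bar a$, where $\delta$ is a unit of norm $b$. Let $\Ap$ be the subtree of the Bruhat--Tits tree fixed by $\OO_{K,p}^\times$. It is a vertex if $p$ is inert and an apartment if $p$ is split.

The lattice $\Lambda_k=\Z_p+p^k\OO_{K,p}$ is at distance $k$ from $\Ap$. For $k\geq1$, let $\ee_k^+$ be the edge from $\Lambda_{k-1}$ to $\Lambda_k$, and let $\ee_k^-$ be its opposite. The group $\TT_p$ permutes transitively the outward edges ending at distance $k$. The stabilizer $\TT^{(k)}$ of $\ee_k^\pm$ is the image of $\Lambda_k^\times$.

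Fix $r\geq1$ such that $\eta_1$ and $\eta_2$ are trivial on $1+p^r\OO_{K,p}$. For $k\geq r$, let $\Phi_{p,k}$ be $\vol(\TT^{(k)})^{-1}$ times the characteristic function of $\{\gamma:\gamma\ee_k^-=\ee_r^+\}$.

\begin{lemma}\label{localp}
Put $n=k+r-1$.
\begin{itemize}
\item[(i)] There is $\omega\in F^\times$, independent of $k$, such that $\Orb_p(x,\Phi_{p,k})$ equals $\omega$ if $\ord_px=-n$, and $0$ otherwise.
\item[(ii)] $J_p(\Phi_{p,k})=C_p\alpha^k+C_p'(p/\alpha)^k$ for constants $C_p\neq0$ and $C_p'$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We have $\ord_px(\gamma)=-n$ if and only if $\Ap$ and $\gamma\Ap$ are at distance $n$. An edge $t_1\ee_r^+=\gamma t_2\ee_k^-$ points away from $\Ap$ and towards $\gamma\Ap$. Such an edge exists exactly when the distance is $n$, and it is then the $r$-th edge of the geodesic from $\Ap$ to $\gamma\Ap$. The pairs $(t_1,t_2)$ that contribute thus form one coset of $\TT^{(r)}\times\TT^{(k)}$.

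It remains to show that $\Omega_p$ is constant on the supports of the $\Phi_{p,k}$. Take $\gamma$ in such a support, primitive in $\OO_{B,p}$. Both $\gamma$ and its conjugate $\bar\gamma_1-\gamma_2j$ map $\Lambda_0$ into $\Lambda_r$. This gives
\[
\gamma_1\equiv\bar\gamma_2\bar\delta\equiv-\bar\gamma_1\pmod{p^r}.
\]
So $\gamma_1\equiv a\sqrt{-d_K}$ with $a\in\Z_p^\times$. By (A), $\Omega_p(\gamma)$ does not depend on $a$.

(ii) Let $\mathrm U$ send an oriented edge to the sum of the $p$ edges that precede it without backtracking. Then $\mathrm U\ee_k^-$ is the $\TT^{(k)}$-orbit of $\ee_{k+1}^-$. On the Iwahori invariants of $\pi_p$, the operator $\mathrm U$ and its transpose have the distinct eigenvalues $\alpha$ and $p/\alpha$. Computing $J_p$ in dual eigenbases gives the stated shape, and $C_p$ is a non-zero multiple of $\xi_\varphi(\ee_r^+)\xi_\psi(\ee_r^+)$. Here $\xi_\varphi$ is the function on oriented edges obtained by applying $\lambda_{\varphi,p}$ to the translates of an $\alpha$-eigenvector, and $\xi_\psi$ is its analogue after reversing edges. By irreducibility $\xi_\varphi\neq0$, and
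\[
\xi_\varphi(t\ee)=\varphi(t)^{-1}\xi_\varphi(\ee),\qquad
\alpha\,\xi_\varphi(\ee)=\sum_{\ee'\text{ follows }\ee}\xi_\varphi(\ee').
\]
Suppose that $\xi_\varphi(\ee_r^+)=0$. As $\varphi$ is trivial on $\TT^{(r)}$, these relations force $\xi_\varphi$ to vanish on all outward edges. For an edge $\ee$ inside $\Ap$, they then give $\alpha\xi_\varphi(\ee)=\zeta\xi_\varphi(\ee)$ with $\zeta$ a root of unity. Since $\alpha$ has complex absolute value $\sqrt p$, we get $\xi_\varphi(\ee)=0$. Every sufficiently long path without backtracking from a given edge ends in one of these two kinds of edges. So $\xi_\varphi=0$, a contradiction. The same argument applies to $\xi_\psi$.
\end{proof}

\subsection{The primes in $S$}
By \cite{Pra1990}, the space $\Hom_{\GL_2(\Q_\ell)}(\pi_{g,\ell}\otimes\pi_{h,\ell},\pi_{f,\ell})$ has dimension at most one. It is non-zero if one of the three representations is a principal series. If all three are unramified, a generator is non-zero on the spherical vectors. We view elements of $\pi_{g,\ell}\otimes\pi_{h,\ell}$ as functions of $(n_1,n_2)\in(\Q_\ell^\times)^2$.

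\begin{prop}\label{localS}
For $\ell\in S$, this space has a non-zero element $\tau_\ell$. There is an $F$-valued $\Phi_\ell\in C_c^\infty(B_\ell^\times/\Q_\ell^\times)$, with regular support if $\ell$ is non-split in $K$, such that:
\begin{itemize}
\item[(i)] $J_\ell(\Phi_\ell)\neq0$;
\item[(ii)] the function $\Psi_\ell(n_1,n_2)=\one_{\Z_\ell^\times}(n_1+n_2)\Orb_\ell\big(\tfrac{n_1}{n_1+n_2},\Phi_\ell\big)$ lies in $\pi_{g,\ell}\otimes\pi_{h,\ell}$, and $\tau_\ell(\Psi_\ell)(1)\neq0$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\mathcal S=C_c^\infty(B_\ell\times\Q_\ell^\times)$ be the Weil representation of $\GL_2(\Q_\ell)$ of \cite[section 2.1]{YZZ2013}, twisted by $|\det|^{-1}$. The group $\SL_2$ acts on $\phi(\cdot,u)$ through the quadratic form $u\nrd$, and $\mathrm{diag}(a,1)$ sends $\phi(\gamma,u)$ to $\phi(a\gamma,a^{-1}u)$. Put
\[
\Phi_\phi(\gamma)=\int_{\Q_\ell^\times}\phi\big(a\gamma,\nrd(a\gamma)^{-1}\big)\,d^\times a,\qquad
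\kappa(\phi)(n_1,n_2)=\int\phi(\gamma,u)\,\Omega_\ell(\gamma).
\]
The second integral is over the set where $-ubN\gamma_2=n_1$ and $uN\gamma_1=n_2$. This set is empty or a torsor under $\{(a_1,a_2)\in(K_\ell^\times)^2:Na_1=Na_2\}$, and we use the Haar measure. Every test function $\Phi$ is of the form $\Phi_\phi$, and for compatible measures
\begin{equation}\label{kappa}
\kappa(\phi)(x,1-x)=\Orb_\ell(x,\Phi_\phi).
\end{equation}

For fixed $u$, the integral defining $\kappa$ is the tensor product of the maps that construct $\pi_{g,\ell}$ and $\pi_{h,\ell}$ from the binary forms $-ubN$ and $uN$ \cite[sections 1, 3, 4]{JL1970}. So $\kappa$ is an $\SL_2$-equivariant map to $\pi_{g,\ell}\otimes\pi_{h,\ell}$. It commutes with $\mathrm{diag}(a,1)$ because $\Omega_\ell$ is invariant under scalars. Its image consists of all the functions supported on $-n_1/n_2\in bN(K_\ell^\times)$. This image is a direct summand as a representation, since both factors are invariant under twisting by the quadratic character of $K_\ell$.

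The function $\Psi_\ell$ attached to $\Phi_\phi$ is obtained from $\kappa(\phi)$ by restricting to $n_1+n_2\in1+\ell^i\Z_\ell$, for large $i$, and summing over the translates by $\Z_\ell^\times/(1+\ell^i\Z_\ell)$. Both operations come from the group algebra, and together they preserve the value at $1$ of a Kirillov function. It therefore suffices to find $\phi$ with $J_\ell(\Phi_\phi)\neq0$, $\tau_\ell(\kappa\phi)(1)\neq0$ and the required support.

\emph{Split case.} Here $\pi_{g,\ell}$ is a principal series and $\kappa$ is surjective. Both expressions are non-zero linear forms in $\phi$, so some $F$-valued $\phi$ avoids both kernels.

\emph{Non-split case.} Shimizu's theorem (\cite{Shi1972}, cf.\ \cite[section 2.2]{YZZ2013}) states that, for a matrix coefficient $\mu$ of $\pi_\ell$, the formula
\[
\phi\longmapsto\Big(y\mapsto\int_{B_\ell^\times}\phi(\gamma,y/\nrd\gamma)\,\mu(\gamma)\,d\gamma\Big)
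\]
defines an equivariant map $\mathcal S\to\pi_{f,\ell}$. The action of $B_\ell^\times\times B_\ell^\times$ on $\mathcal S$ is smooth and commutes with $\GL_2$, so we may replace $\mu$ by the distribution $J_\ell$. We obtain an equivariant map $\theta$ with $\theta(\phi)(1)=J_\ell(\Phi_\phi)$.

Suppose that $\kappa(\phi)=0$. By \eqref{kappa}, the average of $\Phi_\phi$ against $\varphi\otimes\psi$ over the compact group $\TT_\ell^2$ vanishes on the dense regular set. So this average is zero, and $\theta(\phi)(1)=0$. Applying this to all translates of $\phi$ gives $\theta(\phi)=0$. Thus $\theta=\tau_\ell\circ\kappa$ for some equivariant $\tau_\ell$, and $\tau_\ell(\kappa\phi)(1)=J_\ell(\Phi_\phi)$.

It remains to prove that $J_\ell$ is not supported on the non-regular set $\mathsf N=\TT_\ell\cup\TT_\ell j$. Suppose that it is. Let $\UU_i$ be the congruence subgroup of level $\ell^i$ in a maximal compact subgroup $\UU_0$. For large $i$, the function $\gamma\mapsto J_\ell(\one_{\gamma\UU_i})$ is non-zero and supported on $\mathsf N\UU_i$. It equals $\lambda_{\varphi,\ell}(\gamma\nu)$ for some $\nu\in\pi_\ell^{\UU_i}$. Since $\mathsf N$ has codimension two, this function has $\gg\ell^{2i}$ right translates under $\UU_0$ with disjoint supports. This contradicts $\dim\pi_\ell^{\UU_i}=O(\ell^i)$.
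\end{proof}

We fix these functions and put $\Phi_S=\bigotimes_{\ell\in S}\Phi_\ell$. Let $\Psi\in\pi_g\otimes\pi_h$ be the product of the $\Psi_\ell$ with the new vectors outside $S$. Then $\Hom_{\GL_2(\A_f^p)}(\pi_g\otimes\pi_h,\pi_f)$ is a line, and every generator $\tau$ satisfies
\begin{equation}\label{tau}
a(1,\tau(\Psi))\neq0.
\end{equation}

\section{The Gross--Zagier formula}
In this section we fix a direction $c$ and prove theorem \ref{introA}. Call a prime \emph{good} if it lies outside $S\cup\{p\}$. The letter $m$ denotes a product of good primes. The operators $T_m$ form a basis of $\mathcal H=\Q[T_\ell:\ell\text{ good}]$, with the weight two relations. We keep the notation $n=k+r-1$.

\subsection{The analytic kernel}
Write $\Psi=\sum_ig_i\otimes h_i$ with $g_i,h_i$ spherical outside $S$. At a non-split $v\in S$, the function $\Psi_v$ has compact support. We can therefore arrange that each $g_i\otimes h_i$ is supported at $v$ in a product of compact open sets on which $-n_1/n_2\in bN(K_v^\times)$. Choose lifts $\tilde g_i,\tilde h_i$ as in proposition \ref{lifts}. By (b), we may truncate them to the same compact open sets. Put $\Xi=\sum_i\tilde g_i\tilde h_i$.

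For $x\in\Q\cap(0,1)$, let $\Diff(x)$ be the set of primes $v$ with $x\notin\XX_v$. Since $b>0>x/(x-1)$, Hilbert reciprocity shows that this set has odd cardinality.

Suppose that $x$ contributes to a coefficient of $\Xi$ in \eqref{product}. The support conditions at $S$ and at $p$ show that $\Diff(x)$ consists of good inert primes. At each such prime, exactly one of $xy$ and $(1-x)y$ has odd valuation, so the local factor is divisible by $\eps$. Therefore
\begin{equation}\label{Xi}
\Xi=\eps\,\Xi',
\end{equation}
where $\Xi'\in\VV$ has weight two and trivial nebentypus. Only those $x$ with $\#\Diff(x)=1$ contribute, and the other local factors matter only modulo $\eps$. Lemmas \ref{unram} and \ref{localp} now give
\begin{equation}\label{analytic}
\omega\cdot a(1,T_mU_p^n\Xi')=\sum_{\ell\text{ good, inert}}\big(A_{1,\ell}+A_{2,\ell}\big),
\end{equation}
where
\begin{align*}
A_{1,\ell}&=\sum_{\Diff(x)=\{\ell\}}\Orb^\ell(x)\,W'_{g,\ell}(xm)\,W_{h,\ell}((1-x)m),\\
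A_{2,\ell}&=\sum_{\Diff(x)=\{\ell\}}\Orb^\ell(x)\,W_{g,\ell}(xm)\,W'_{h,\ell}((1-x)m).
\end{align*}
Here $\Orb^\ell(x)$ is the product over $v\neq\ell$ of the orbital integrals of
\[
\Phi=\Phi_S\otimes\Phi_{p,k}\otimes\bigotimes_{v\text{ good}}\Phi_{v,m}.
\]
For a good inert $\ell$, put $u_i=\eta_i(\ell\OO_K)$ and $\tr\tilde\rho_i(\Frob_\ell)=\eps a_i'$. Since $\det\rho_i(\Frob_\ell)=-u_i$, we have
\begin{equation}\label{Wprime}
W_{g,\ell}(\ell^{2e})=u_1^e,\qquad W'_{g,\ell}(\ell^{2e-1})=e\,a_1'u_1^{e-1},
\end{equation}
and similarly for $h$.

\subsection{The geometric kernel}
Let $X=X_\UU$, where $\UU_v=\OO_{B,v}^\times$ for good $v$, $\UU_p$ is the Iwahori subgroup fixing $\ee_1^+$, and $\UU_v$ is $\Z_v^\times$ times a small principal congruence subgroup for $v\in S$. We require that $\Phi_S$ is right invariant under $\UU_S$ and that $\UU_v/\Z_v^\times$ is torsion-free for $v\in S$. The centre acts trivially on $X$, so the $T_m$ are their own transposes.

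Choose $\beta_k^\pm\in B_p^\times$ with $\beta_k^\pm\ee_1^+=\ee_k^\pm$. Define divisors with coefficients in $F$ by
\[
Y=\sum_{\beta\in B_S^\times/\Q_S^\times\UU_S}\Phi_S(\beta)\int_{[\TT]}\varphi(t)\,z(t\beta\beta_r^+)\,dt,\qquad
Y_k=\frac1{\vol\TT^{(k)}}\int_{[\TT]}\psi(t)\,z(t\beta_k^-)\,dt.
\]
They are defined over $H$, and $Y_{k+1}=\mathrm UY_k$. Suppose that $z(\beta)$ occurs in some $T_mY$ and that $z(\beta')$ occurs in some $T_{m'}Y_k$ or $\sigma T_{m'}Y_k$. The regularity of the supports implies
\begin{equation}\label{disjoint}
\beta_v\notin K_v^\times\beta_v'\,\UU_v\qquad\text{for every non-split }v\in S.
\end{equation}
Such primes $v$ exist, so these divisors are disjoint.

For a prime $\ell$ put
\[
\mathrm h_\ell(D,D')=\frac1{[H:K]}\sum_{w\mid\ell}\Big((D,D')_{\chi_1,w}+(D,\sigma D')_{\chi_2,w}\Big).
\]
For good $\ell$ we extend this to divisors of any degree, using intersection numbers on the smooth model.

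Let $\tf\in\mathcal H$ act as the projector to the $f$-isotypic part on finitely many finite-dimensional Hecke modules. These are $H^0$ and $H^1$ of $X$, the ordinary forms of weight two at the level of $\Xi'$, and the modules appearing in the proof of proposition \ref{bad}. Then $\tf Y$ and $\tf Y_k$ have degree zero on each component and $f$-isotypic classes. By \eqref{heegner} and the remark after \eqref{symbol}, their global pairing is the pairing of $P$ and $Q$ multiplied by a fixed non-zero multiple of $J_p(\Phi_{p,k})\prod_{v\in S}J_v(\Phi_v)$. With \eqref{explicit}, lemma \ref{localp} and proposition \ref{localS}, this gives
\begin{equation}\label{global}
\sum_\ell\mathrm h_\ell(\tf Y,\tf Y_k)=\big(C\alpha^k+C'(p/\alpha)^k\big)\langle\bP,\bQ\rangle_c.
\end{equation}
The constants $C\in F^\times$ and $C'\in F$ are independent of $c$ and $\tf$.

\subsection{The good primes}
\begin{prop}\label{good}
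For good $\ell$, the number $\mathrm h_\ell(Y,T_mY_k)$ is $0$ if $\ell$ splits in $K$, and $A_{1,\ell}+A_{2,\ell}$ if $\ell$ is inert.
\end{prop}
\begin{proof}
If $\ell$ splits, the CM points have ordinary reduction. Two points $z(\beta),z(\beta')$ with the same reduction satisfy $\beta^\ell\in K^\times\beta'^\ell\UU^\ell$ \cite[section 8.4]{YZZ2013}. This is excluded by \eqref{disjoint}.

Let $\ell$ be inert. Fix a place of $\bar\Q$ above $\ell$ and a Frobenius element $\Frob_\ell$ at this place. Let $B'$ be the definite quaternion algebra obtained from $B$ by changing the invariants at $\ell$ and $\infty$. We recall from \cite[section 11]{Car1986a} and \cite[section 8.2]{YZZ2013} that there are an embedding $K\subset B'$ and a $K$-compatible isomorphism $B_f'^{\,\ell}\cong B_f^\ell$ with the following properties.
\begin{itemize}
\item In the limit over all levels prime to $\ell$, the set of supersingular points is $B'^\times\backslash(B_f^{\ell,\times}\times\Z)$, where $B'^\times$ acts on $\Z$ through $\ord_\ell\nrd$.
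\item For $\beta_\ell\in\Q_\ell^\times\OO_{B,\ell}^\times$, the point $z(\beta)$ reduces to $[\beta^\ell,\ord_\ell\nrd\beta_\ell]$.
\item Frobenius acts by an odd translation of $\Z$.
\end{itemize}

\emph{Step 1: the position of $B'$.} Write $\Frob_\ell=\rec(s)\sigma$ on $K^{ab}$, with $s\in K_f^\times$ and $s_\ell$ a unit. By \eqref{reciprocity}, $\Frob_\ell z(1)=z(sj)$ at every level, including those that do not contain $\hat\Z^\times$. Reducing this equality produces an element $j'\in B'^\times$ whose image in $B_f^\ell$ is $s^\ell j$. Thus $B'=K\oplus Kj'$. Restriction to $\Q^{ab}$ shows that $Ns$ is a negative rational number times a uniformizer at $\ell$. Hence $\ord_\ell(j'^2)=-1$.

\emph{Step 2: the weights.} We have $\rho_i(\Frob_\ell)v_i=\eta_i(\bar s)v_i'$ and $\rho_i(\Frob_\ell)^2=u_i$. The Cayley--Hamilton identity for $\tilde\rho_i(\Frob_\ell)$ shows that $c_i(\Frob_\ell^2)$ equals $a_i'u_i^{-1}\rho_i(\Frob_\ell)$ plus a scalar. If the induced place $w$ of $H$ has degree $d$ over $K$, it follows that
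\[
\chi_i(\Frob_w)=d\,a_i'u_i^{-1}\eta_i(\bar s).
\]
Conjugation by $G_K$ multiplies $\chi_1$ by $(\varphi\psi)^{-1}$ and $\chi_2$ by $\varphi^{-1}\psi$. These factors cancel those by which the divisors transform. So all $[H:K]/d$ places above $\ell$ contribute equally. Writing $\mathrm i$ for the intersection number at $w$, we find
\begin{equation}\label{weights}
\mathrm h_\ell(Y,T_mY_k)=\frac{a_1'\eta_1(\bar s)}{u_1}\,\mathrm i(Y,T_mY_k)+\frac{a_2'\eta_2(\bar s)}{u_2}\,\mathrm i(Y,\sigma T_mY_k).
\end{equation}

\emph{Step 3: the intersection numbers.} For regular $\gamma\in B'^\times$, let $e(\gamma)=e$ if $\ord_\ell(m\,x(\gamma))=2e-1$, and let $e(\gamma)=0$ if this valuation is even. By Gross's theorem \cite{Gro1986}, $e(\gamma)$ is the length of the locus on which the corresponding isogeny of degree $m$ extends to the canonical liftings. Consequently (cf.\ \cite[chapter III]{GZ1986}, \cite[section 8.2]{YZZ2013})
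\[
\mathrm i(Y,T_mY_k)=\iint_{[\TT]^2}\varphi(t_1)\psi(t_2)\sum_{\gamma\in B'^\times/\Q^\times}e(\gamma)\,\Phi^\ell(t_1^{-1}\gamma t_2)\,dt_1dt_2.
\]
Only regular $\gamma$ occur. By the Hasse norm theorem, their double cosets correspond to the $x\in\Q\cap(0,1)$ with $\Diff(x)=\{\ell\}$. Unfolding and using \eqref{equiv}, we get
\[
\mathrm i(Y,T_mY_k)=\sum_{x=x(\gamma)}e(\gamma)\,\Orb^\ell(x)\prod_{v\neq\ell}\Omega_v(\gamma)^{-1}.
\]

Suppose that $e=e(\gamma)\neq0$. Write $\gamma=\gamma_1+\gamma_2j'$, scaled so that $\ord_\ell\nrd\gamma=\ord_\ell m$. Then $\ord_\ell\gamma_2=e$ and $2\ord_\ell\gamma_1=\ord_\ell((1-x)m)$. Away from $\ell$ we have $\gamma=\gamma_1+\gamma_2sj$. As $\eta_1$ and $\eta_2$ are trivial on $K^\times$,
\[
\prod_{v\neq\ell}\Omega_v(\gamma)^{-1}=\eta_1(\bar s)^{-1}\,u_1^e\,W_{h,\ell}((1-x)m).
\]
The root of unity $\eta_1(\bar s)$ cancels in \eqref{weights}. By \eqref{Wprime}, the first term there equals $A_{1,\ell}$.

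For the second term, \eqref{reciprocity} replaces $\gamma$ in the argument of $\Phi^\ell$ by $\gamma j=\gamma_2sb+\gamma_1j$. This element has invariant $x=1-x(\gamma)$, and
\[
\prod_{v\neq\ell}\Omega_v(\gamma j)^{-1}=\eta_2(\bar s)^{-1}\,u_2^e\,W_{g,\ell}(xm).
\]
So the second term equals $A_{2,\ell}$.
\end{proof}

\subsection{The primes in $S$}
\begin{prop}\label{bad}
For $\ell\in S$ and all $k\geq r$, we have $\mathrm h_\ell(\tf Y,\tf Y_k)=0$.
\end{prop}
\begin{proof}
Let $D_k$ be $\tf Y_k$ or $\sigma\tf Y_k$. We show that N\'eron's symbol of $\tf Y$ and $D_k$ vanishes at each place above $\ell$. For this we may enlarge the local field.

Suppose that $\ell$ splits. By \eqref{disjoint}, the supports have distinct reductions already on the curve of maximal level at $\ell$. So there is no horizontal intersection. After a finite extension, $X$ has a regular model whose ordinary locus is smooth and is a union of Igusa curves (\cite[chapter 13]{KM1985}, \cite[section 9]{Car1986a}). The CM points reduce to this locus. The group $B_f^{\ell,\times}$ acts on its components through the reduced norm. Hence the free module on these components is Eisenstein, and $\tf$ kills it. Thus $\tf Y$ has degree zero on every component of the special fibre, and there is no vertical correction either.

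Suppose that $\ell$ is non-split, and define $B'$ as before. We use the uniformization of the basic locus by the Lubin--Tate tower if $B_\ell$ is split, and by the Drinfeld tower otherwise (\cite[chapter 6]{RZ1996}, \cite[sections 8.2, 8.3]{YZZ2013}). This locus has the form
\[
B'^\times\backslash(\mathcal M_\infty\times B_f^{\ell,\times})/\UU,
\]
and $z(\beta)=[m_0\beta_\ell,\beta^\ell]$. The stabilizer of $m_0$ in $B_\ell'^\times\times B_\ell^\times$ is the diagonal $K_\ell^\times$. For each $\beta$, the formula
\[
\iota_\beta(\gamma)=[\gamma_\ell m_0\beta_\ell,\gamma^\ell\beta^\ell]
\]
defines a continuous map from the compact set $\Sigma=B'^\times\A_f^\times\backslash B_f'^\times$ to $X(L)$. Here $L$ is a finite extension of the completed maximal unramified extension of $\Q_\ell$. We have $\iota_\beta(t)=z(t\beta)$.

The divisor $Y$ involves finitely many maps $\iota_\beta$. All the $D_k$ are supported in the images of $\iota_1$ and $\iota_j$. By \eqref{disjoint}, these two images are disjoint from those of the $\iota_\beta$.

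A regular model extends N\'eron's symbol to a function on $X(L)^2$ that is locally constant off the diagonal. By compactness, the functions $\xi_k(\gamma)=(\iota_\beta(\gamma),D_k)$ lie in a finite-dimensional space of automorphic forms on $\Sigma$. This space is spherical at good primes and independent of $k$ and $\tf$. The symbol of $\tf Y$ and $D_k$ is a linear combination of the periods $\int_{[\TT]}\varphi(t)(\tf\xi_k)(t)\,dt$. Now $\tf\xi_k$ is zero or lies in the transfer of $f$ to $B'$. That representation has no non-zero $\varphi^{-1}$-equivariant functional at $\ell$, by the choice of $B$. So the periods vanish.
\end{proof}

\subsection{The prime $p$}
\begin{prop}\label{atp}
There is $d\geq1$ such that $\mathrm h_p(\tf Y,\tf Y_{k+d})-\mathrm h_p(\tf Y,\tf Y_k)\to0$ as $k\to\infty$.
\end{prop}
\begin{proof}
Fix $w\mid p$ and $\chi\in\{\chi_1,\chi_2\}$. We may pass to a finite extension $L$ of $H_w$, composing $\chi_w$ with the norm.

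For $k\geq k_0\geq r$, the divisors $\tf Y_k$ and $\sigma\tf Y_k$ are fixed linear combinations of divisors $\mathrm U^{k-k_0}z_{k_0}$. Here $(z_k)$ is a sequence of CM points whose $p$-components are the successive edges, oriented inwards, of a ray leaving $\Ap$. We treat one such sequence. By \eqref{reciprocity}, inertia at $w$ acts on it through an open subgroup of $\TT^{(r)}\cong\Z_p$. Choosing $k_0$ and $L$ suitably, we may assume that the fields $L_k=L(z_k)$ are the layers of a totally ramified $\Z_p$-extension of $L=L_{k_0}$. Then $\mathrm U^{k-k_0}z_{k_0}$ is the Galois orbit of $z_k$.

Let $X^0$ be the curve with maximal level at $p$, which has good reduction. Let $x_k\in X^0$ correspond to the source of the edge of $z_k$. It is a quasi-canonical lifting of level $p^k$. The point $z_k$ is $x_k$ equipped with its canonical subgroup, and $x_{k-1}$ is the quotient. The valuation of the Hasse invariant of $x_k$ tends to zero. Hence $x_{k-1}\equiv\Frob(x_k)\bmod p^{1/2}$ for large $k$ (\cite{Gro1986}, \cite[chapter 3]{Kat1973}; for split $p$ this is Serre--Tate theory).

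Let $q=p^d$ be the cardinality of the residue field of $L$, and restrict $k$ to a class modulo $d$. The $x_k$ then lie in one residue disc, with a parameter $t$ defined over $\OO_L$. We have $\ord_pt(x_k)\to0$. For some $\mu>0$ and all large $k$,
\begin{equation}\label{frob}
t(x_{k-d})\equiv t(x_k)^q\pmod{p^\mu}.
\end{equation}

Since $f$ is old at $p$, every element of $\pi^\UU$ is a sum of maps that factor through the two projections $X\to X^0$. Morphisms $X^0\to E$ send residue discs into residue discs. Apply \eqref{symbol} and (MT), and pull back along the canonical subgroup section. The contribution of the orbit of $z_k$ is then a fixed linear combination of $p^k$, which comes from base points, and of terms
\[
\chi_w\big(N_{L_k/L}\,\vartheta(x_k)\big),
\]
where $\vartheta$ is an invertible analytic function on an annulus $r_0<|t|<1$.

Factor $\vartheta=a\,t^i\vartheta^+\vartheta^-$, with $a\in L^\times$, $\vartheta^+\in\OO_L[\![t]\!]^\times$ and $|\vartheta^--1|\leq r_0/|t|$. The constant $a$ contributes a multiple of $p^k$, so we may assume that $a=1$.

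In a totally ramified $\Z_p$-extension, after decreasing $\mu$, we have
\[
N_{L_k/L_{k-d}}(u)\equiv u^q\bmod p^\mu\quad(u\in\OO_{L_k}),\qquad
\mathrm{Tr}_{L_k/L}\,\OO_{L_k}\subset p^{k-k_1}\OO_L,
\]
for large $k$ and a constant $k_1$ (\cite[section 3.1]{Tat1967}, \cite{Win1983}). Combine the first congruence with \eqref{frob} and with $\ord_pt(x_k)\to0$. After decreasing $\mu$ again, we obtain
\[
\frac{N_{L_k/L_{k-d}}\,\vartheta(x_k)}{\vartheta(x_{k-d})}\equiv1\pmod{p^\mu}.
\]
The logarithms of these ratios are bounded, so their traces to $L$ tend to zero. On units, $\chi_w$ is a linear function of the logarithm. Therefore
\[
\chi_w\big(N_{L_k/L}\,\vartheta(x_k)\big)-\chi_w\big(N_{L_{k-d}/L}\,\vartheta(x_{k-d})\big)\longrightarrow0.
\]
A common multiple of the finitely many integers $d$ has the required property.
\end{proof}

\subsection{Conclusion}
We say that an equivariant map $\tau:\pi_g\otimes\pi_h\to\pi_f$ is \emph{defined over $F$} if it sends the $F$-valued Kirillov functions invariant under $\mathrm{diag}(\hat\Z^{p,\times},1)$ to $F$-valued functions.

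\begin{teo}\label{main}
There is a non-zero equivariant map $\tau$, defined over $F$ and independent of $c$, such that
\[
e_f(\tilde g\tilde h)=\eps\,\langle\bP,\bQ\rangle_c\,\tau(\breve g\otimes\breve h)
\]
for all $\breve g\in\pi_g$ and $\breve h\in\pi_h$, and all lifts $\tilde g,\tilde h$ in the direction $c$.
\end{teo}
\begin{proof}
The equivariant map $\breve g\otimes\breve h\mapsto e_f(\breve g\breve h)$ kills $\Psi$ by \eqref{Xi}. By \eqref{tau}, it is zero. It follows from proposition \ref{lifts} that $e_f(\tilde g\tilde h)$ does not depend on the lifts. We can thus write $e_f(\tilde g\tilde h)=\eps D_c(\breve g\otimes\breve h)$, where $D_c:\pi_g\otimes\pi_h\to\pi_f$ is equivariant. By \eqref{tau}, the map $D_c$ is determined by $a(1,D_c(\Psi))=a(1,e_f\Xi')$.

Equation \eqref{analytic} and proposition \ref{good} extend by linearity from $T_m$ to $\tf^2$. With the projection formula, they give
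\[
\omega\cdot a(1,\tf^2U_p^n\Xi')=\sum_{\ell\text{ good}}\mathrm h_\ell(\tf Y,\tf Y_k).
\]
By (d), the left side is $\omega\alpha^{k+r-1}a(1,D_c(\Psi))+o(1)$. Using \eqref{global} and proposition \ref{bad}, we deduce
\[
\mathrm h_p(\tf Y,\tf Y_k)=\alpha^k\Big(C\langle\bP,\bQ\rangle_c-\omega\alpha^{r-1}a(1,D_c(\Psi))\Big)+o(1).
\]
The number $\alpha$ is a $p$-adic unit and is not a root of unity. So proposition \ref{atp} forces the bracket to vanish. Normalize $\tau$ by $a(1,\tau(\Psi))=C\omega^{-1}\alpha^{1-r}\in F^\times$. Then $D_c=\langle\bP,\bQ\rangle_c\,\tau$.

Finally, let $s\in\mathrm{Aut}(\C/F)$ act on roots of unity through $u\in\hat\Z^\times$. The semilinear map $W(y)\mapsto s(W(u^{-1}y))$ commutes with the group action on each of the three Kirillov models. It fixes $\Psi$. So the conjugate of $\tau$ by $s$ is equivariant and satisfies the same normalization. It therefore equals $\tau$, and $\tau$ is defined over $F$.
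\end{proof}

\section{Derivatives along Hida families}\label{secapp}
In this section we apply theorem \ref{main} to Hida families. We assume that $p$ is inert and that $\eta_1,\eta_2$ are unramified at $p$.

\subsection{The linear term at $(2,1,1)$}
Let $\mathscr O$ be the completed local ring, over $\bar\Q_p$, of the product of the families $\Hf,\Hg,\Hh$ at our point. Let $I$ be its maximal ideal, and let $k,l,m\in\mathscr O$ now denote the three weights.

Choose test vectors $\breve\Hg,\breve\Hh$ of some tame level $M$, and an $\mathscr O$-linear functional $\lambda$ on the $\Hf$-isotypic forms of level $M$. We assume that their specializations at $(2,1,1)$ are defined over $F$. The square-root $p$-adic $L$-function is
\[
\Ls=\lambda\Big(e_{\Hf}\,e^{\ord}\Big(\breve\Hg\cdot\sum_{p\nmid n}\langle n\rangle^{(k-l-m)/2}a_n(\breve\Hh)q^n\Big)\Big)\in\mathscr O.
\]
Let $\breve g,\breve h$ be the $p$-depleted specializations of the test vectors, and put
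\[
C_\lambda=\lambda(\tau(\breve g\otimes\breve h))\in F.
\]
We call the test data \emph{non-degenerate} if $C_\lambda\neq0$. This only says that the local trilinear forms at the primes dividing $M$ do not vanish on them. It holds for Hsieh's choice, whose local zeta integrals are non-zero \cite[section 6]{Hsi2021}, after enlarging $F$ if necessary. His normalization differs from ours by the congruence number of $\Hf$ and by square roots of local factors.

Let $\langle\!\langle\,,\rangle\!\rangle$ be the Garrett--Nekov\'a\v r height of \cite{BSV2025}. It is the $I/I^2$-valued Bockstein pairing of the self-dual twist of $V_{\Hf}\otimes V_{\Hg}\otimes V_{\Hh}$, for the local condition at $p$ given by the ordinary line of $V_{\Hf}$.

\begin{teo}\label{linear}
We have $\Ls\in I$ and $\Ls\equiv\pm C_\lambda\langle\!\langle\bP,\bQ\rangle\!\rangle\bmod I^2$. The sign depends only on conventions.
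\end{teo}
\begin{proof}
It suffices to apply an arbitrary tangent vector $\partial:\mathscr O\to\bar\Q_p[\eps]$. The second factor in the definition of $\Ls$ is $p$-depleted, so we may also deplete the first without changing the ordinary projection. Under $\partial$, the two factors then become lifts of $\breve g$ and $\breve h$ in some direction $c$. Theorem \ref{main} gives
\[
\partial(\Ls)=\eps\,C_\lambda\langle\bP,\bQ\rangle_c.
\]

Under $\partial$, the self-dual Galois representation becomes the tensor product of a self-dual deformation of $V_p(E)$ with the deformation of $V$ given by the trace-free parts of $c_1$ and $c_2$. The Bockstein pairing is the sum of the two corresponding pairings. The first deformation preserves the orthogonal decomposition $V=\Ind\varphi\oplus\Ind\psi$, so its pairing vanishes on $(\bP,\bQ)$.

For the second pairing, restrict to $H$, which multiplies it by $[H:\Q]$. It is then linear in the element of $\Hom(G_H,\bar\Q_p)\otimes\End(V)$ that defines the deformation. For an ordinary elliptic curve, the Bockstein pairing of a character $\chi$ is the Mazur--Tate height up to a universal sign (\cite[section 11.3]{Nek2006}, \cite{Nek1993}). So the second pairing is that of definition \ref{defheight}, up to this sign. By \eqref{explicit}, the scalar parts of $c_1$ and $c_2$ do not affect its value on $(\bP,\bQ)$.
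\end{proof}

\subsection{A corollary}
\begin{cor}\label{bsd}
Assume that the test data are non-degenerate and that $E$ does not have CM by a subfield of $H$.
\begin{itemize}
\item[(i)] If $\ord_{s=1}L(E,\rho,s)=2$, then $\dim E(\rho)=2$ and $\Ls^2=\mathrm{Reg}_p(E,\rho)$ in $(I^2/I^3)/F^{\times2}$.
\item[(ii)] If $\ord_{s=1}L(E,\rho,s)>2$, then $\Ls^2\in I^4$.
\item[(iii)] If some first derivative of $\Ls$ at $(2,1,1)$ is non-zero, then $\ord_{s=1}L(E,\rho,s)=\dim E(\rho)=2$.
\end{itemize}
\end{cor}
\begin{proof}
By the Gross--Zagier formula of \cite{YZZ2013}, $P\neq0$ if and only if $L'(E/K,\varphi,1)\neq0$, and likewise for $Q$ and $\psi$.

In case (i) both points are non-zero. Under our hypothesis on $E$, Nekov\'a\v r's extension of Kolyvagin's theorem \cite{Nek2007} shows that each of them spans its eigenspace in $E(H)\otimes F$. So $(\bP,\bQ)$ is a basis of $E(\rho)$. The pairing is skew-symmetric, so its discriminant in this basis is $\langle\!\langle\bP,\bQ\rangle\!\rangle^2$. The formula now follows from theorem \ref{linear}.

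In case (ii) one of the two points is zero, so $\Ls\in I^2$. Since the order of vanishing of $L(E,\rho,s)$ is at least $2$, (iii) follows from (i) and (ii).
\end{proof}

\end{document}
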